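\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[nottoc]{tocbibind}

\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\def\Ra{{\rm Ra}}
\def\Pr{{\rm Pr}}
\def\Nu{{\rm Nu}}

\title{The sharp logarithm in the one-third law for heat transport by flows with bounded forcing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
For Rayleigh-B\'enard convection between no-slip plates, in any dimension $d\ge2$ and at any Prandtl number, we prove
\[
\Nu\lesssim \Ra^{\frac13}(\ln\Ra)^{\frac16}+\Big(\frac{\Ra}{\Pr}\Big)^{\frac12}.
\]
This improves both branches of the bound of Choffrut, Nobili and Otto, and removes the logarithm from the second one. The bound holds for every force that has at most the size and the power of buoyancy. In this class we show that it is sharp for $d\ge3$ and $\Pr\ge\Ra^{1/3}$: we construct steady Navier-Stokes flows, based on a Riesz product, with $\Nu\sim\Ra^{1/3}(\ln\Ra)^{1/6}$. Thus Malkus' bound $\Nu\lesssim\Ra^{1/3}$ does not follow from the equations of motion if buoyancy enters only through the maximum principle and the energy balance. For convection at $\Pr=\infty$ we reduce the correction to $(\ln\ln\Ra)^{1/6}$, and we give a counterexample to the key estimate in a recent proof of the bound without correction.
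\end{abstract}

\newpage
\tableofcontents
\newpage

\section{Introduction}

We study the heat carried across the strip $[0,L)^{d-1}\times[0,1]$, $d\ge2$, by horizontally periodic solutions of
\begin{equation}\label{NS}
\left\{\begin{array}{rcll}
\frac1{\Pr}\big(\partial_tu+(u\cdot\nabla)u\big)-\Delta u+\nabla p&=&f\quad&{\rm for}\ 0<z<1\,,\\
\nabla\cdot u&=&0&{\rm for}\ 0<z<1\,,\\
\partial_tT+u\cdot\nabla T-\Delta T&=&0&{\rm for}\ 0<z<1\,,\\
(u,T)&=&(0,1)\quad&{\rm for}\ z=0\,,\\
(u,T)&=&(0,0)&{\rm for}\ z=1\,,
\end{array}\right.
\end{equation}
where $u=(u',u^z)$, $0\le T\le1$ and $0<\Pr\le\infty$. The transport is measured by the Nusselt number
\[
\Nu=\Big\langle\int_0^1(Tu^z-\partial_zT)\,dz\Big\rangle .
\]
The brackets are the horizontal and long-time average. They are defined in Section \ref{notations}, together with the notion of weak solution.

Rayleigh-B\'enard convection is the case $f=\Ra\,Te_z$. By the maximum principle and the energy inequality, its Leray solutions satisfy
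\begin{equation}\label{ADM}
|f|\le\Ra\qquad\mbox{and}\qquad\Big\langle\int_0^1|\nabla u|^2dz\Big\rangle\le\Ra(\Nu-1)<\infty\,,
\end{equation}
see \cite[Section 1.2]{CNO}. We call a weak solution of (\ref{NS}) \emph{admissible} if it satisfies (\ref{ADM}), whatever the origin of $f$. Throughout, $\Ra$ is larger than a universal constant, and the constants in $\lesssim$ depend only on $d$. Our main results are the following two theorems.

\begin{theorem}[Upper bound]\label{th1}\ \\
Let $d\ge2$, $L>0$ and $0<\Pr\le\infty$. Every admissible solution satisfies
\begin{equation}\label{UP}
\Nu\lesssim\Ra^{\frac13}(\ln\Ra)^{\frac16}+\Big(\frac{\Ra}{\Pr}\Big)^{\frac12}.
\end{equation}
If $\Pr=\infty$ and $f=\Ra\,Te_z$, then
\begin{equation}\label{UPINF}
\Nu\lesssim\Ra^{\frac13}(\ln\ln\Ra)^{\frac16}.
\end{equation}
\end{theorem}

\begin{theorem}[Optimality of the logarithm]\label{th2}\ \\
Let $d\ge3$, $L\ge1$ and $\Ra^{1/3}\le\Pr\le\infty$. There is a smooth stationary admissible solution with
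\begin{equation}\label{LOW}
\Nu\gtrsim\Ra^{\frac13}(\ln\Ra)^{\frac16}.
\end{equation}
For $\Pr=\infty$ its force has the form $f=\Ra\,\beta e_z$ with $0\le\beta\le1$.
\end{theorem}

In the range of Theorem \ref{th2}, the largest admissible Nusselt number is therefore comparable to $\Ra^{1/3}(\ln\Ra)^{1/6}$. At $\Pr=\infty$ the extremal flow differs from convection in one respect only: the scalar $\beta$ that drives it is not the scalar $T$ that it transports.

The upper bound comes from a linear estimate. It takes the place of the maximal regularity theorem of Choffrut, Nobili and Otto \cite{CNO-MR}, and it requires no restriction on the horizontal wave numbers.

\begin{theorem}[Boundary layer estimate]\label{th3}\ \\
Let $\eps\ge0$ and let $u$ be a weak solution of
\begin{equation}\label{STOKES}
\left\{\begin{array}{rcll}
\eps\partial_tu-\Delta u+\nabla p&=&f_0+f_1\quad&{\rm for}\ 0<z<1\,,\\
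\nabla\cdot u&=&0&{\rm for}\ 0<z<1\,,\\
u&=&0&{\rm for}\ z=0\,.
\end{array}\right.
\end{equation}
Then, for $0<\delta\le\frac14$,
\begin{equation}\label{BL}
\begin{split}
\Big\langle\frac1\delta\int_0^\delta|u^z|\,dz\Big\rangle\lesssim{}&
\delta^2\Big(\ln\frac1\delta\Big)^{\frac12}\sup|f_0|+\delta^2\Big\langle\int_0^1|f_1|\frac{dz}z\Big\rangle\\
&+\delta\Big\langle\int_0^1|u^z|^2dz\Big\rangle^{\frac12}.
\end{split}
\end{equation}
If $\eps=0$, the factor $\delta$ in the last term can be replaced by $\delta^2$.
\end{theorem}

The law $\Nu\sim\Ra^{1/3}$ was predicted by Malkus \cite{Malkus}. The bound $\Nu\lesssim\Ra^{1/2}$, uniform in $\Pr$, is due to Howard \cite{Howard} and to Doering and Constantin \cite{DC96}. At $\Pr=\infty$, Constantin and Doering \cite{CD99} proved $\Nu\lesssim\Ra^{1/3}(\ln\Ra)^{2/3}$. Doering, Otto and Reznikoff \cite{DOR} lowered the correction to $(\ln\Ra)^{1/3}$, and Otto and Seis \cite{OS} lowered it to $(\ln\ln\Ra)^{1/3}$. Nobili and Otto \cite{NO} showed that the background field method cannot remove it. At finite Prandtl number, after the perturbative result of Wang \cite{Wang}, the best bound known to us is that of \cite{CNO},
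\[
\Nu\lesssim(\Ra\ln\Ra)^{\frac13}+\Big(\frac{\Ra\ln\Ra}{\Pr}\Big)^{\frac12}.
\]
For $\Pr\le(\Ra/\ln\Ra)^{1/3}$, estimate (\ref{UP}) becomes $\Nu\lesssim(\Ra/\Pr)^{1/2}$, which joins Howard's bound at $\Pr=1$.

Chanillo and Malchiodi \cite{CM} state that $\Nu\lesssim\Ra^{1/3}$ at $\Pr=\infty$, which would be stronger than (\ref{UPINF}). Their argument, in the arXiv version, bounds the convective flux in the boundary layer using only the Stokes equation and the supremum of the temperature. In Section \ref{App} we show by a short example that no such bound exists. We therefore regard the statement as open.

Flows that maximize transport when only the enstrophy is constrained were constructed by Doering and Tobasco \cite{DT} and by Kumar \cite{Kumar}. Near the plates they require forces much larger than $\Ra$. Our flow works differently. A fast wind blows along the plate, and its streamlines are spread and squeezed sideways on $N\sim\ln\Ra$ length scales. The sideways displacement does not depend on the height, so the large scales do not shear the small ones apart. Each scale needs a force only at its own distance from the plate, whereas at the plate the $N$ contributions to $\partial_z^2u^z$ add up to $N^{1/2}\Ra$. The heat flux is the cube root of this quantity.

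Several ideas are borrowed. The treatment of $(u\cdot\nabla)u$ in $L^1(dz/z)$ is from \cite{CNO}, and the factorization of the Stokes problem follows \cite{CNO-MR}. For (\ref{UPINF}) we combine the maximum principle with an inequality of \cite{DOR}, as was done in \cite{OS}. The lower bound uses a form of the variational principle in \cite{DT}, with a test function modelled on Lighthill's thermal boundary layer \cite{Lighthill}. Riesz products and the Zygmund class are classical \cite{Zygmund}, and the link between Zygmund vector fields and quasisymmetric flows goes back to Reimann \cite{Reimann}.

Three questions are left open. We do not decide whether convection itself obeys $\Nu\lesssim\Ra^{1/3}$ at large $\Pr$, whether the term $(\Ra/\Pr)^{1/2}$ is attained, or whether the logarithm is needed for $d=2$.

\section{The upper bound in the strip}

\subsection{From the strip to the half space}

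We argue by duality. Fix $z_0\in(0,\frac14]$, $t_0>0$ and a smooth function $\theta(x',t)$, supported in $0<t<t_0$, with $|\theta|\le1$. In the upper half space consider
\begin{equation}\label{DUAL}
\left\{\begin{array}{rcll}
(-\eps\partial_t-\Delta)(-\Delta)\Phi&=&\theta\,\delta_{z=z_0}\quad&{\rm for}\ z>0\,,\\
\Phi\;=\;\partial_z\Phi&=&0&{\rm for}\ z=0\,,\\
\Phi&=&0&{\rm for}\ t\ge t_0\,.
\end{array}\right.
\end{equation}
Let $\eta(z)\in[0,1]$ be smooth, with $\eta=1$ for $z\le\frac12$ and $\eta=0$ for $z\ge\frac34$. Define
\begin{align*}
v&:=\big(\nabla'\partial_z(\eta\Phi),\,-\Delta'(\eta\Phi)\big)\,,\\
K&:=(-\eps\partial_t-\Delta)(-\Delta)(\eta\Phi)-\theta\,\delta_{z=z_0}\,.
\end{align*}
The field $v$ is divergence-free and vanishes at $z=0$ and near $z=1$. The commutator $K$ is supported in $\frac12\le z\le\frac34$. With $\chi:=(-\eps\partial_t-\Delta)(\eta\Phi)$, the condition $\nabla\cdot u=0$ gives
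\[
\langle u\cdot(-\eps\partial_t-\Delta)v\rangle'=\langle u'\cdot\nabla'\partial_z\chi-u^z\Delta'\chi\rangle'=\langle\nabla u^z\cdot\nabla\chi\rangle'.
\]
Since $-\Delta\chi=\theta\,\delta_{z=z_0}+K$, testing (\ref{STOKES}) with $v$ yields
\begin{equation}\label{ID}
\begin{split}
\int_0^{t_0}\langle\theta\,u^z|_{z=z_0}\rangle'dt={}&\int_0^{t_0}\!\!\int_0^1\langle(f_0+f_1)\cdot v-Ku^z\rangle'dz\,dt\\
&+\eps\int_0^1\langle u_0\cdot v|_{t=0}\rangle'dz\,,
\end{split}
\end{equation}
where $u_0$ is the initial velocity.

\subsection{The dual problem in the upper half space}

At a fixed height we write $\|g\|^2=\int_\R\langle|g|^2\rangle'dt$.

\begin{proposition}[Estimates for the dual problem]\label{pr1}\ \\
Problem (\ref{DUAL}) has a solution, smooth in $(x',t)$ and with three locally bounded derivatives in $z$, for which
\begin{align}
|v|&\lesssim\frac{z_0^2}{z_0+z}\,,\label{V1}\\
\int_{2z_0}^1\|v\|^2\,z\,dz&\lesssim z_0^4\,t_0\,,\label{V2}\\
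\sup_z\|K\|&\lesssim z_0\,t_0^{\frac12}\,.\label{V3}
\end{align}
If $\eps=0$, then (\ref{V3}) holds with $z_0^2$ in place of $z_0$.
\end{proposition}

Let $(k',\omega)$ be the Fourier variables of $(x',t)$. Put $k=|k'|$ and $\mu=(k^2-i\eps\omega)^{1/2}$, so that ${\rm Re}\,\mu\ge\max\{k,|\mu|/\sqrt2\}$. The solution is built from the multiplier
\[
E(r):=\int_0^re^{-k(r-\sigma)}e^{-\mu\sigma}d\sigma\,,\qquad r\ge0\,.
\]
We denote a multiplier and its operator by the same letter. The next lemma is proved in Section \ref{tec}.

\begin{lemma}\label{lemma1}\ \\
The operator $E(r)$ preserves the property of vanishing for $t\ge t_0$. In the operator norm of $L^\infty_{x',t}$,
\begin{equation}\label{E1}
\|\nabla'^nE(r)\|_{\infty\to\infty}+r\|\nabla'^n\partial_rE(r)\|_{\infty\to\infty}\lesssim r^{1-n},\qquad n=0,1,2\,.
\end{equation}
The multiplier satisfies
\begin{gather}
|E(r)|+r|\partial_rE(r)|\lesssim re^{-kr/2},\qquad|\mu E(r)|\lesssim1\,,\label{E2}\\
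(1+k)(1+|\mu|)\,|\partial_r^nE(r)|\lesssim1\qquad\mbox{for }\tfrac14\le r\le1,\ 0\le n\le3\,.\label{E3}
\end{gather}
\end{lemma}

\subsection{Proof of Proposition \ref{pr1}}

We set $\Phi(z):=G(z)\theta$, where
\begin{equation}\label{GREEN}
G(z):=\int_0^{\min\{z,z_0\}}E(z-\sigma)E(z_0-\sigma)\,d\sigma\,.
\end{equation}
Extended by zero to $r<0$, $E$ is the fundamental solution of $(\partial_r+k)(\partial_r+\mu)$. Hence $G=\partial_zG=0$ at $z=0$ and
\[
(k+\partial_z)(\mu+\partial_z)G=E(z_0-z)\,,\qquad(k-\partial_z)(\mu-\partial_z)E(z_0-z)=\delta_{z=z_0}\,.
\]
Together with the first statement of Lemma \ref{lemma1}, this is (\ref{DUAL}). The regularity holds because $\partial_z^nG$, $n\le3$, grows at most polynomially in $(k',\omega)$.

\medskip\noindent
\underline{Argument for (\ref{V1}):}
As $E(0)=0$, one $z$-derivative of (\ref{GREEN}) produces no boundary term. For $z\le2z_0$ we put one horizontal derivative on $E(z_0-\sigma)$ and the remaining derivative on $E(z-\sigma)$. By (\ref{E1}) both factors are bounded, so $|v|\lesssim z_0$. For $2z_0\le z\le1$ we put all derivatives on $E(z-\sigma)$. Since $z-\sigma\ge z/2$, we get $|v|\lesssim z^{-1}\int_0^{z_0}(z_0-\sigma)d\sigma\le z_0^2/z$.

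\medskip\noindent
\underline{Argument for (\ref{V2}):}
For $2z_0\le z\le1$, estimate (\ref{E2}) bounds the multiplier of $\theta\mapsto v(z)$ by a constant times
\[
k^2|G|+k|\partial_zG|+k|G|\lesssim z_0^2\,k(1+kz)e^{-kz/4}\lesssim z_0^2\,ke^{-kz/8}.
\]
Now $\int_0^\infty k^2e^{-kz/4}z\,dz\le16$ for all $k$, and $\|\theta\|^2\le t_0$. Plancherel's theorem gives the claim.

\medskip\noindent
\underline{Argument for (\ref{V3}):}
The multiplier of $\theta\mapsto K(z)$ is
\[
\big([\partial_z^4,\eta]-(\mu^2+k^2)[\partial_z^2,\eta]\big)G\,.
\]
On its support $z-\sigma\in[\frac14,1]$. By (\ref{E3}) and (\ref{E2}) it is bounded by a constant times
\[
(1+|\mu|)^2\sum_{n\le3}|\partial_z^nG|\lesssim\int_0^{z_0}\frac{1+|\mu|}{1+k}\,|E(r)|\,dr\lesssim z_0\,.
\]
If $\eps=0$, then $\mu=k$ and the integral is $\lesssim z_0^2$.\qed

\subsection{Proof of Theorem \ref{th3}}

We use (\ref{V1}) for $z\le2z_0$, and the Cauchy-Schwarz inequality with (\ref{V2}) for $z\ge2z_0$:
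\[
\int_0^{t_0}\!\!\int_0^1\langle|v|\rangle'dz\,dt\lesssim z_0^2t_0+z_0^2t_0\Big(\int_{2z_0}^1\frac{dz}z\Big)^{\frac12}\lesssim z_0^2\Big(\ln\frac1{z_0}\Big)^{\frac12}t_0\,.
\]
This controls the term with $f_0$ in (\ref{ID}). For the terms with $f_1$ and $u_0$ we use (\ref{V1}), and for the term with $K$ we use (\ref{V3}). Taking the supremum over $\theta$, we obtain
\begin{align*}
\int_0^{t_0}\langle|u^z(\cdot,z_0,t)|\rangle'dt\lesssim{}&z_0^2\Big(\ln\frac1{z_0}\Big)^{\frac12}t_0\sup|f_0|+z_0^2\int_0^{t_0}\!\!\int_0^1\langle|f_1|\rangle'\frac{dz}z\,dt\\
&+z_0\Big(t_0\int_0^{t_0}\!\!\int_0^1\langle|u^z|^2\rangle'dz\,dt\Big)^{\frac12}+\eps\int_0^1\langle|u_0|\rangle'dz\,.
\end{align*}
If $\eps=0$, the third term carries the factor $z_0^2$. It remains to average over $z_0\in(0,\delta)$, divide by $t_0$ and let $t_0\to\infty$.\qed

\subsection{Proof of Theorem \ref{th1}}

The flux $q(z,t):=\langle Tu^z-\partial_zT\rangle'$ satisfies $\partial_t\langle T\rangle'+\partial_zq=0$. Since $0\le T\le1$,
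\begin{equation}\label{FLUX}
\Big|\int_0^{t_0}\big(q(z,t)-q(\tilde z,t)\big)dt\Big|\le1\qquad\mbox{for almost all }z,\tilde z\,.
\end{equation}
Averaging over $z\in(0,1)$ and $\tilde z\in(0,\delta)$ gives the standard inequality
\begin{equation}\label{NUD}
\Nu\le\Big\langle\frac1\delta\int_0^\delta|u^z|\,dz\Big\rangle+\frac1\delta\,.
\end{equation}

\medskip\noindent
\underline{Argument for (\ref{UP}):}
We apply Theorem \ref{th3} with $\eps=1/\Pr$, $f_0=f$ and $f_1=-\eps(u\cdot\nabla)u$. The inequalities of Hardy and Poincar\'e, together with (\ref{ADM}), give
\[
\Big\langle\int_0^1|f_1|\frac{dz}z\Big\rangle\le\frac{2\,\Ra\,\Nu}{\Pr}\,,\qquad(\Nu-1)^2\le\Big\langle\int_0^1|u^z|^2dz\Big\rangle\le\Ra(\Nu-1)\,.
\]
In particular $\Nu\le1+\Ra$. We may assume $\Nu\ge8$ and take $\delta=2/\Nu$ in (\ref{NUD}) and (\ref{BL}). Then
\[
\Nu\lesssim\frac{\Ra(\ln\Ra)^{\frac12}}{\Nu^2}+\frac{\Ra}{\Pr\,\Nu}+\Big(\frac{\Ra}{\Nu}\Big)^{\frac12}.
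\]
According to which term is the largest, we have $\Nu^3\lesssim\Ra(\ln\Ra)^{1/2}$, or $\Nu^2\lesssim\Ra/\Pr$, or $\Nu^3\lesssim\Ra$.

\medskip\noindent
\underline{Argument for (\ref{UPINF}):}
We use the Hardy-Rellich inequality of \cite{DOR}: if $k>0$, $(k^2-\partial_z^2)^2w=k^2\vartheta$ on $(0,1)$ and $w=\partial_zw=0$ at both ends, then
\[
\int_0^1|w|^2\frac{dz}{z^3}\lesssim{\rm Re}\int_0^1\vartheta\,\bar w\,\frac{dz}z\,.
\]
Since $\Delta^2u^z=-\Ra\,\Delta'T$ and $\langle u^z\rangle'=0$, it implies
\[
X:=\Big\langle\int_0^1|u^z|^2\frac{dz}{z^3}\Big\rangle\lesssim\Ra\Big\langle\int_0^1Tu^z\frac{dz}z\Big\rangle .
\]
Here $X<\infty$ by $H^2$-regularity for the Stokes equation and Hardy's inequality. We split the last integral at $\delta_0=\Ra^{-1/3}$. By the Cauchy-Schwarz inequality the lower part is at most $\delta_0X^{1/2}$. In the upper part we write $\langle Tu^z\rangle'=q+\partial_z\langle T\rangle'$, use (\ref{FLUX}) for the first term and integrate the second by parts. This bounds it by $\Nu\ln(1/\delta_0)+1/\delta_0$. Young's inequality and (\ref{UP}) now give
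\[
X\lesssim\Ra^{\frac43}(\ln\Ra)^2.
\]
Let $R=\Ra^{-1/3}\ln\Ra$. Theorem \ref{th3} is uniform in $L$ and requires no condition at $z=1$, so we may apply it to $u(Rx,t)$ with $\eps=0$. For $\delta\le R/4$ this gives
\[
\Big\langle\frac1\delta\int_0^\delta|u^z|\,dz\Big\rangle\lesssim\delta^2\Ra\Big(\ln\frac R\delta\Big)^{\frac12}+\delta^2\frac{X^{1/2}}R\lesssim\delta^2\Ra\Big(\ln\frac R\delta\Big)^{\frac12}.
\]
We conclude from (\ref{NUD}) with $\delta=\Ra^{-1/3}(\ln\ln\Ra)^{-1/6}$.\qed

\section{Optimality of the logarithm}

It suffices to treat $d=3$, and we write $x'=(x,y)$. We work in a strip of large height $H$ and horizontal period $LH$, and rescale in Section \ref{ProofTh2}.

\subsection{From a Riesz product to a flow}

Given $N\ge1$ and $\ell>0$, let $\ell_j=4^j\ell$ and $c_j(\alpha)=\cos(\alpha/\ell_j)$. For $s\in[0,\frac12]$ define
\[
\lambda(s,\alpha):=\prod_{j=1}^N\big(1+s\,c_j(\alpha)\big)\,,\qquad Y(s,\alpha):=\int_0^\alpha\lambda(s,\tilde\alpha)\,d\tilde\alpha\,.
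\]
An overline denotes the mean in $\alpha$. We have $\lambda>0$ and $\overline\lambda=1$, so $Y(s,\cdot)$ is an odd diffeomorphism of $\R$ that commutes with the translation by $2\pi\ell_N$. Its velocity field $Z$, defined by
\[
Z(s,Y(s,\alpha))=\partial_sY(s,\alpha)\,,
\]
is odd and $2\pi\ell_N$-periodic in $y$. Let $U(s,y)$ be the periodic function of mean zero with $\partial_yU=Z$. The following two lemmas are proved in Section \ref{tec}.

\begin{lemma}\label{lemma2}\ \\
For all $s,y$ and $r>0$,
\begin{equation}\label{ZYG}
|Z(s,y+r)+Z(s,y-r)-2Z(s,y)|\lesssim r\,.
\end{equation}
Moreover, there is a universal $C_1$ such that for every $\kappa\ge C_1^N$
\begin{equation}\label{CRUDE}
\kappa^{-1}\le\lambda\le\kappa\,,\qquad\ell_N\le\kappa\ell\,,\qquad|\partial_s^i\partial_y^nU|\le\kappa\ell^{2-n}\quad(0\le i,n\le6)\,.
\end{equation}
\end{lemma}

\begin{lemma}\label{lemma3}\ \\
We have
\[
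\overline{\Big(\int_0^{1/2}\lambda^{3/2}ds\Big)^{2/3}}\gtrsim N^{\frac16}.
\]
\end{lemma}

We now fix the parameters. Choose $\Lambda\in[H^{1/3},2H^{1/3}]$ such that $8\Lambda$ divides $LH$. Set $\kappa=\Lambda^{1/100}$ and let $N$ be the largest integer with $C_1^N\le\kappa$, so that $N\sim\ln H$. Choose $\ell\in[\Lambda^{2/3},2\Lambda^{2/3}]$ such that $2\pi\ell_N$ divides $LH$.

The first part of the flow is a system of rolls of width $\sim\Lambda$. Let $\xi(x)=\Lambda\xi_0(x/\Lambda)$, where $\xi_0$ is a fixed smooth $8$-periodic function of mean zero with
\[
\xi_0=1\mbox{ on }[-3,-2]\,,\quad1\le\xi_0\le2\mbox{ on }[-2,-1]\,,\quad\xi_0(x)=-x\mbox{ on }[-1,0]\,.
\]
For $0\le z\le H/2$ put
\[
W(z):=\eta\Big(\frac z{2\Lambda}\Big)\frac{z^2}2+\Big(1-\eta\Big(\frac z{2\Lambda}\Big)\Big)\Lambda\,,\qquad P_0:=W(z)\int_0^x\xi\,.
\]
Thus $W=z^2/2$ for $z\le\Lambda$, $W\ge\Lambda$ for $z\ge\Lambda$, and $W=\Lambda$ for $z\ge2\Lambda$.

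The second part moves the streamlines sideways. Let $s(x)=s_0(x/\Lambda)$, where $s_0$ is a fixed smooth $8$-periodic function with range $[0,\frac12]$, supported in $(-3,-2)$ modulo $8$. Let $\rho$ be a real even Schwartz function whose Fourier transform is supported in $(-1,1)$ and equals $1$ near the origin. We set
\begin{align*}
\tilde U(s,y,z)&:=\int_\R\rho(\tau)\,U(s,y-z\tau)\,d\tau\,,\\
P_1&:=\Lambda\,\partial_xs\,\Big(\frac{z^2}2\tilde U-\frac{z^4}{12}\partial_y^2\tilde U\Big)(s(x),y,z)\,.
\end{align*}
All frequencies of $U$ have modulus at least $1/\ell_N$, so $P_1=0$ for $z\ge\ell_N$. We extend $P:=P_0+P_1$ evenly across $z=H/2$ and define
\[
u:=(\nabla'\partial_zP,\,-\Delta'P)\,,\qquad p:=\partial_z\Delta P\,.
\]
This field is smooth and divergence-free, it vanishes on both plates, and
\begin{equation}\label{POL}
-\Delta u+\nabla p=(\Delta^2P)\,e_z\,.
\end{equation}

\begin{proposition}[Force and dissipation]\label{pr2}
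\[
|\Delta^2P|\lesssim1\,,\qquad|(u\cdot\nabla)u|\lesssim H\,,\qquad\int_0^H\langle|\nabla u|^2\rangle'dz\lesssim H\,.
\]
\end{proposition}

\begin{proposition}[Heat transport]\label{pr3}\ \\
Let $u\cdot\nabla T=\Delta T$, with $T=1$ at $z=0$ and $T=0$ at $z=H$. Then
\[
F:=\int_0^H\langle|\nabla T|^2\rangle'dz\gtrsim N^{\frac16}.
\]
\end{proposition}

\subsection{Proof of Proposition \ref{pr2}}

By symmetry we consider $z\le H/2$. Clearly $|\nabla^nP_0|\lesssim\Lambda^{4-n}$ for $n\le4$. Write $\nabla_\perp=(\partial_y,\partial_z)$ and $\Delta_\perp=\partial_y^2+\partial_z^2$. From (\ref{CRUDE}),
\begin{equation}\label{UT}
|\partial_s^i\nabla_\perp^n\tilde U|\lesssim\kappa\ell^{2-n}\qquad(0\le i,n\le6)\,.
\end{equation}
Since $P_1$ is supported in $z\le\kappa\ell\le\Lambda$, it follows that
\begin{equation}\label{P1}
|\partial_x^i\nabla_\perp^nP_1|\lesssim\kappa^5\Lambda^{-i}\ell^{4-n}\qquad(i+n\le4)\,.
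\end{equation}
Hence $|u|\lesssim\Lambda^2$ and $|\nabla u|\lesssim\Lambda$. For $z\ge2\Lambda$ we have $u=-\Lambda\,\partial_x\xi\,e_z$ and $|\nabla u|\lesssim1$. As $\Lambda^3\sim H$, this proves the last two estimates. By (\ref{P1}) the terms of $\Delta^2P_1$ that contain $x$-derivatives are bounded, so it remains to bound $\Delta_\perp^2P_1$.

We claim that, for $i+n\le6$,
\begin{equation}\label{LP}
|\partial_z^i\partial_y^n\tilde U|\lesssim z^{2-i-n}\qquad\mbox{if }i\ge1\mbox{ or }n\ge3\,.
\end{equation}
Given this, Leibniz' rule yields
\[
\Delta_\perp^2\Big(\frac{z^2}2\tilde U\Big)=2\,\partial_y^2\tilde U+O(1)\,,\qquad\Delta_\perp^2\Big(\frac{z^4}{12}\partial_y^2\tilde U\Big)=2\,\partial_y^2\tilde U+O(1)\,.
\]
The two large terms cancel, and $|\Delta_\perp^2P_1|\lesssim1$.

\medskip\noindent
\underline{Argument for (\ref{LP}):}
We omit the variable $s$. The derivative equals $z^{-i-n}\int\gamma(\tau)U(y-z\tau)d\tau$, where $\hat\gamma(\zeta)$ is a constant multiple of $\zeta^{i+n}\hat\rho^{(i)}(\zeta)$. In the stated cases $\hat\gamma$ vanishes to third order at the origin. So $\gamma=\partial_\tau\gamma_1$, where $\gamma_1$ is a Schwartz function that annihilates affine functions, and
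\[
\partial_z^i\partial_y^n\tilde U=z^{1-i-n}\int\gamma_1(\tau)\,Z(y-z\tau)\,d\tau\,.
\]
Subtracting an affine function, we may assume $Z(y)=Z(y+z)=0$. Apply (\ref{ZYG}) at a maximum point of $|Z|$ in $[y,y+z]$, with $r$ the distance to the nearer endpoint. This gives $|Z|\lesssim z$ on $[y,y+z]$, and then on $[y-z,y]$ by (\ref{ZYG}) at $y$. Iterating (\ref{ZYG}) with $r=z$ gives $|Z(y-z\tau)|\lesssim z(1+|\tau|)^2$, and (\ref{LP}) follows.\qed

\subsection{Proof of Proposition \ref{pr3}}

Let $\varphi$ be a Lipschitz function that vanishes on the plates, and let $J=\varphi u+j$ be bounded and divergence-free. Then $\langle J^z\rangle'$ does not depend on $z$. By the boundary conditions and the equation for $T$,
\[
\langle J^z\rangle'=-\int_0^H\langle J\cdot\nabla T\rangle'dz=\int_0^H\langle(\nabla\varphi-j)\cdot\nabla T\rangle'dz\,.
\]
Therefore
\begin{equation}\label{VAR}
\big(\langle J^z\rangle'\big)^2\le2F\int_0^H\langle|\nabla\varphi|^2+|j|^2\rangle'dz\,.
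\end{equation}
We construct $\varphi$ and $J$ for $-3\Lambda\le x\le0$ and $z\le H/2$. They are zero on the rest of the period in $x$. Across $z=H/2$ we extend $\varphi$ and $J^z$ evenly and $J'$ oddly, which is the symmetry of $u$.

\medskip\noindent
\underline{Coordinates along the flow:}
Define $\alpha(x,y)$ by $y=Y(s(x),\alpha)$. From now on $\lambda$ stands for $\lambda(s(x),\alpha)$. Put
\[
m:=\lambda\,\xi(x)W(z)\,,\qquad u_*:=\nabla\alpha\times\nabla m\,.
\]
Outside the support of $s$ we have $\alpha=y$, $\lambda=1$ and $u_*=u$. For $-3\Lambda\le x\le-2\Lambda$ and $z\le\Lambda$,
\[
u_*=\Big(\Lambda z,\ \Lambda\,\partial_xs\,zZ,\ -\Lambda\,\partial_xs\,\frac{z^2}2\partial_yZ\Big).
\]
The first two components follow from $\partial_y\alpha=1/\lambda$ and $\partial_x\alpha=-\partial_xs\,Z/\lambda$. The third follows because $u_*$ is divergence-free and vanishes at $z=0$. The difference $e:=u-u_*$ is divergence-free. Since $\partial_y\tilde U=Z$ at $z=0$ and $\ell^3\sim\Lambda^2$, estimate (\ref{UT}) gives for $z\le2\kappa$
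\begin{equation}\label{ERR}
|e'|\lesssim\frac{\kappa^2\ell^2}\Lambda+\kappa^3\lesssim\kappa^2\Lambda^{\frac13},\qquad|e^z|\lesssim\frac{\kappa^3\ell^2}{\Lambda^2}+\frac{\kappa^4}\ell\lesssim\frac{\kappa^4}\ell\,.
\end{equation}

\medskip\noindent
\underline{The test functions:}
Define
\[
B(x,\alpha):=\Big(1+\frac1\Lambda\int_{-3\Lambda}^{\min\{x,-2\Lambda\}}\lambda(s(\tilde x),\alpha)^{\frac32}d\tilde x\Big)^{\frac23},\qquad B_*(\alpha):=B(0,\alpha)\,.
\]
Then $1\le B\le2\kappa$ and $|\partial_\alpha\ln\lambda|+|\partial_\alpha\ln B|\lesssim\sum_j\ell_j^{-1}\lesssim\ell^{-1}$. Since $s$ takes every value in $[0,\frac12]$ and $|\partial_xs|\lesssim1/\Lambda$, Lemma \ref{lemma3} gives
\begin{equation}\label{BSTAR}
\overline{B_*}\gtrsim N^{\frac16}.
\end{equation}
Let
\[
b:=\begin{cases}\Lambda B&\mbox{for }x\le-2\Lambda\,,\\[2pt]
\big(\Lambda^2B_*^2+\int_0^zW(\tilde z)\,1_{\{\tilde z>\sqrt\Lambda\}}\,d\tilde z\big)^{1/2}&\mbox{for }x>-2\Lambda\,,\end{cases}
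\]
and
\[
\Theta:=\Lambda(B-1)\,\eta\Big(\frac mb\Big)\,,\qquad\varphi:=-\Theta_m\,.
\]
Subscripts denote the partial derivatives of $\Theta$ as a function of $(x,z,\alpha,m)$.

The two definitions of $\Theta$ and $\varphi$ match at $x=-2\Lambda$, where $m=\Lambda W$. For $z\le\sqrt\Lambda$ the values of $b$ agree. For larger $z$ we have $m>b$ on both sides. Indeed, if $z\le\Lambda$ then $m\ge\Lambda^2/2$ and $b^2\lesssim\Lambda^3$, and if $z\ge\Lambda$ then $m\ge\Lambda^2$ and $b^2\le C\Lambda^3+\Lambda H/2<\Lambda^4$.

At $x=-3\Lambda$ we have $\Theta=\varphi=0$. Near $x=0$ and near $z=0$ we have $m<b/2$, so that $\varphi=0$ and $\Theta=\Lambda(B-1)$. In particular $\nabla\Theta\times\nabla\alpha=0$ near $x=0$. Hence, after the extension by zero, $\varphi$ is Lipschitz and the field
\[
\nabla\Theta\times\nabla\alpha=\varphi u_*+j_0\,,\qquad j_0:=(\Theta_xe_x+\Theta_ze_z)\times\nabla\alpha\,,
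\]
is divergence-free. So is $\varphi e+j_1$, where $j_1:=e_z\int_z^{H/2}e\cdot\nabla\varphi\,d\tilde z$. We take
\[
j:=j_0+j_1\,,\qquad J:=\varphi u+j\,.
\]

\medskip\noindent
\underline{The region $-3\Lambda\le x\le-2\Lambda$:}
Here $m\le b$ means
\[
z\le h:=(2B/\lambda)^{\frac12},\qquad\mbox{and}\qquad\kappa^{-\frac12}\le h\le2\kappa\,.
\]
Both $\varphi$ and $j$ vanish for $z>h$. For $z\le h$ the function $\varphi$ equals $1-1/B$ times a fixed smooth function of $z^2/h^2$. By the definition of $B$,
\begin{equation}\label{LIGHT}
\Lambda B_x=\tfrac23\lambda^{\frac32}B^{-\frac12}\sim\frac\lambda h\,,
\end{equation}
where $B_x$ is taken at fixed $\alpha$. Since $\Theta_z=0$, $|\Theta_x|\lesssim\Lambda B_x$ and $e_x\times\nabla\alpha=e_z/\lambda$, we obtain $|\partial_z\varphi|+|j_0|\lesssim1/h$.

At fixed $\alpha$, the $x$-derivatives of $\ln\lambda$ and $\ln B$ are $O(\kappa^2/\Lambda)$. Also $|\nabla\alpha|\lesssim\kappa$. Thus $|\nabla'\varphi|\lesssim\kappa/\ell\lesssim1/h$. With (\ref{ERR}) this gives $|e\cdot\nabla\varphi|\lesssim\kappa^3\Lambda^{-1/3}$ and
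\begin{equation}\label{J1}
|j_1|\lesssim\kappa^4\Lambda^{-\frac13}\lesssim\min\{1,1/h\}\,.
\end{equation}
Altogether $\int(|\nabla\varphi|^2+|j|^2)dz\lesssim1/h$. Because $dy=\lambda\,d\alpha$, relation (\ref{LIGHT}) shows that this region contributes to the integral in (\ref{VAR}) at most a constant times
\[
\frac1\Lambda\int_{-3\Lambda}^{-2\Lambda}\overline{(\lambda/h)}\,dx\lesssim\overline{B_*}\,.
\]

\medskip\noindent
\underline{The region $-2\Lambda\le x\le0$:}
Here $\alpha=y$, $\Theta_x=0$ and $j_1=0$. Fix $y$ and put $b_0=\Lambda B_*$, so that $\Lambda\le b_0\le2\kappa\Lambda$. The functions $\varphi$ and $j$ are supported in $\{b/2\le\xi W\le b\}$. On this set $z\ge\frac12$. Since $\xi\ge|x|/2$, its section at height $z$ has length at most $2b/W$. From $0\le\partial_zb\le W/b$ we get
\[
|\nabla\varphi|+|j|\lesssim\frac{b_0}b\Big(\frac Wb+\frac{|\partial_zW|}W+\frac1\ell\Big)\,,
\]
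and therefore
\[
\iint(|\nabla\varphi|^2+|j|^2)\,dx\,dz\lesssim b_0^2\int_{1/2}^{H/2}\Big(\frac W{b^3}+\frac{|\partial_zW|^2}{W^3b}+\frac1{\ell^2Wb}\Big)dz\,.
\]
Each of the three integrals on the right is $\lesssim1/b_0$:
\begin{itemize}
\item For $z>\sqrt\Lambda$ we have $W=\partial_z(b^2)$, so the first is at most $\Lambda^{3/2}b_0^{-3}+2/b_0$.
\item For the second we use $b\ge b_0$. The quotient $|\partial_zW|^2/W^3$ is $O(z^{-4})$ for $z\le\Lambda$, is $O(1/\Lambda)$ on $[\Lambda,2\Lambda]$, and vanishes for $z\ge2\Lambda$.
\item In the third, the range $z\le3\Lambda$ gives $O(\ell^{-2}b_0^{-1})$. For $z\ge3\Lambda$ we have $W=\Lambda$ and $b\gtrsim(\Lambda z)^{1/2}$, which gives $\ell^{-2}\Lambda^{-3/2}H^{1/2}\le\ell^{-2}\lesssim1/b_0$ up to a constant.
\end{itemize}
The double integral is thus $\lesssim\Lambda B_*$, and this region also contributes $O(\overline{B_*})$ to the integral in (\ref{VAR}).

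\medskip\noindent
\underline{Conclusion:}
At $z=0$ we have $J^z=\Lambda B_x/\lambda+j_1^z$. By (\ref{J1}),
\[
\langle J^z\rangle'=\tfrac18\overline{B_*}+O(1)\,.
\]
Now (\ref{VAR}) and (\ref{BSTAR}) give $F\gtrsim\overline{B_*}\gtrsim N^{1/6}$ for large $H$.\qed

\subsection{Proof of Theorem \ref{th2}}\label{ProofTh2}

By (\ref{POL}), the field $u$ solves the stationary momentum equation with the force
\[
f_H:=(\Delta^2P)\,e_z+\frac1{\Pr}(u\cdot\nabla)u\,.
\]
Proposition \ref{pr2} gives a universal $C_0\ge1$ such that $|f_H|\le C_0$ whenever $\Pr\ge H$. We choose $H=(\Ra/2C_0)^{1/3}$, which is at most $\Pr$. The functions
\[
Hu(H\,\cdot)\,,\qquad H^2p(H\,\cdot)\,,\qquad T(H\,\cdot)\,,\qquad f:=H^3f_H(H\,\cdot)
\]
solve (\ref{NS}), and $|f|\le\Ra/2$. For a stationary solution, $\Nu$ is the mean of $|\nabla T|^2$. Hence Proposition \ref{pr3} gives $\Nu=HF\gtrsim H(\ln H)^{1/6}$, which is (\ref{LOW}). The rescaled dissipation is $O(H^4)$, and for large $\Ra$ this is less than $\Ra(\Nu-1)$. So (\ref{ADM}) holds. If $\Pr=\infty$ the force is vertical, and adding the gradient $\frac12\Ra\,e_z$ brings it to the stated form.\qed

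\section{Proof of main technical lemmas}\label{tec}

\subsection{Proof of Lemma \ref{lemma1}}

\noindent
\underline{Argument for (\ref{E1}):}
We start from the subordination formula
\[
e^{-\mu\sigma}=\int_0^\infty e^{-\mu^2\tau}\,\frac{\sigma\,e^{-\sigma^2/4\tau}}{\sqrt{4\pi}\,\tau^{3/2}}\,d\tau\,.
\]
The operator $e^{-\mu^2\tau}$ maps $\theta$ to $e^{\tau\Delta'}\theta(\cdot,t+\eps\tau)$, so it preserves the property of vanishing for $t\ge t_0$. The same then holds for $E(r)$.

Let $A$ be a product of $n\le3$ factors, each of which is a horizontal derivative or $(-\Delta')^{1/2}$. The kernel of $Ae^{\tau\Delta'}$ has norm $C\tau^{-n/2}$ in $L^1(\R^{d-1})$. Integrating in $\tau$, we find
\[
\|Ae^{-\mu\sigma}\|_{\infty\to\infty}\lesssim\sigma^{-n},
\]
uniformly in $L$ and $\eps$. The case $\eps=0$ is the same bound for $e^{-k\sigma}$. In the integral that defines $E(r)$, one of $\sigma$ and $r-\sigma$ is at least $r/2$, and we let $A$ act on the corresponding factor. This gives $\|AE(r)\|_{\infty\to\infty}\lesssim r^{1-n}$. The bound for $\partial_rE$ follows from the first of the identities
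\begin{equation}\label{DE}
\partial_rE=e^{-\mu r}-kE=e^{-kr}-\mu E\,.
\end{equation}

\medskip\noindent
\underline{Argument for (\ref{E2}) and (\ref{E3}):}
Since ${\rm Re}\,\mu\ge k$, we have $|E|\le re^{-kr}$. Then (\ref{DE}) gives
\[
|\partial_rE|\le(1+kr)e^{-kr},\qquad|\mu E|\le(2+kr)e^{-kr},
\]
and (\ref{E2}) follows. By (\ref{DE}), $\partial_r^nE$ is the sum of $(-k)^nE$ and of $e^{-\mu r}$ times a polynomial in $(k,\mu)$. For $\frac14\le r\le1$ we have $(1+|\mu|)|E|\lesssim e^{-k/8}$ and $|e^{-\mu r}|\le e^{-|\mu|/8}$. As $k\le|\mu|$, this proves (\ref{E3}).\qed

\subsection{Proof of Lemma \ref{lemma2}}

For $0\le n\le N$ write $\lambda=\lambda_{\le n}\lambda_{>n}$, according to whether $j\le n$ or $j>n$. We have
\begin{equation}\label{EXP}
\lambda_{\le n}=\sum_{\nu\in\{0,\pm1\}^n}\Big(\frac s2\Big)^{\sum|\nu_j|}\exp\Big(i\alpha\sum_j\frac{\nu_j}{\ell_j}\Big).
\end{equation}
If $j$ is the smallest index with $\nu_j\ne0$, the modulus of the frequency lies in
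\begin{equation}\label{FREQ}
\Big[\frac2{3\ell_j},\frac4{3\ell_j}\Big]\,,
\end{equation}
and the coefficients of all such terms add up to $s(1+s)^{n-j}$. In particular $\lambda_{\le n}$ has mean one. The $s$-derivatives of the coefficients are nonnegative, so $\partial_s\lambda_{\le n}$ has a primitive in $\alpha$ that is bounded by
\begin{equation}\label{PRIM}
\frac32\sum_{j\le n}\ell_j\,\partial_s\big(s(1+s)^{n-j}\big)\lesssim\sum_{j\le n}\ell_j2^{n-j}\lesssim\ell_n\,.
\end{equation}

\medskip\noindent
\underline{Argument for (\ref{ZYG}):}
For an interval $I$, let $n(I)$ be the number of $j\in\{1,\dots,N\}$ with $2\pi\ell_j\le|I|$. With $n=n(I)$,
\[
|\partial_\alpha\ln\lambda_{>n}|+|\partial_\alpha\partial_s\ln\lambda_{>n}|\lesssim\sum_{n<j\le N}\frac1{\ell_j}\lesssim\frac1{|I|}\,.
\]
Thus $\ln\lambda_{>n}$ and $\partial_s\ln\lambda_{>n}$ have bounded oscillation on $I$. Either $n=0$ and $\lambda_{\le n}=1$, or $I$ contains a period of $\lambda_{\le n}$. In both cases $\int_I\lambda_{\le n}\sim|I|$. Let $\alpha_0$ be an endpoint of $I$. An integration by parts with (\ref{PRIM}) gives $|\int_I\lambda_{>n}\,\partial_s\lambda_{\le n}|\lesssim|I|\,\lambda_{>n}(\alpha_0)$. Hence
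\begin{equation}\label{AVE}
|Y(I)|=\int_I\lambda\sim|I|\,\lambda_{>n}(\alpha_0)\,,\qquad\frac{\int_I\partial_s\lambda}{\int_I\lambda}=\sum_{j>n}\frac{c_j(\alpha_0)}{1+s\,c_j(\alpha_0)}+O(1)\,.
\end{equation}
The last quotient is the difference quotient of $Z$ over $Y(I)$.

Let $I_1,I_2$ be the preimages of $[y-r,y]$ and $[y,y+r]$, labelled so that $n_1=n(I_1)\le n_2=n(I_2)$. Take $\alpha_0$ to be their common endpoint. If $n_1<n_2$, the first part of (\ref{AVE}) gives
\[
1=\frac{|Y(I_2)|}{|Y(I_1)|}\gtrsim4^{n_2-n_1-1}\Big(\frac23\Big)^{n_2-n_1}.
\]
So $n_2-n_1\lesssim1$. By the second part of (\ref{AVE}), the two difference quotients differ by $O(1)$, which is (\ref{ZYG}).

\medskip\noindent
\underline{Argument for (\ref{CRUDE}):}
By scaling we may take $\ell=1$. The period $2\pi4^N$, the function $1/\lambda$ and the derivatives of $\lambda$ up to any fixed order are bounded by $C^N$. Bounds of this form are preserved under products, under integration over a period, and by the chain rule for the inverse of $Y(s,\cdot)$. They therefore hold for $Z$ and $U$.\qed

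\subsection{Proof of Lemma \ref{lemma3}}

Put
\[
a:=\partial_s\ln\lambda=\sum_{j=1}^N\frac{c_j}{1+s\,c_j}\,,\qquad S:=\sum_{j=1}^Nc_j^2\,.
\]
By (\ref{FREQ}), a nonempty product of distinct $c_j$ has mean zero. So the off-diagonal terms of $\overline{\lambda a^2}$ vanish, and $\overline{\lambda a^2}\le4N$. Again by (\ref{FREQ}), the frequency $2/\ell_j$ does not occur in $\lambda$, so $\overline{\lambda S}=N/2$.

Fix $s$ and regard $\lambda$ as a probability density on a period. Since $0\le S\le N$, the event $S\ge N/4$ has probability at least $\frac13$. The event $|a|>5\sqrt N$ has probability at most $\frac4{25}$. Hence the set
\[
\mathcal G:=\big\{(s,\alpha):\ S\ge N/4,\ |a|\le5\sqrt N\big\}
\]
satisfies $\overline{\lambda1_{\mathcal G}}\ge\frac16$ for every $s$.

Now fix $\alpha$ with $S\ge N/4$. Then
\[
\partial_sa=-\sum_j\frac{c_j^2}{(1+s\,c_j)^2}\le-\frac N9\,,
\]
so the section of $\mathcal G$ at $\alpha$ has length at most $90N^{-1/2}$. H\"older's inequality in $s$ gives
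\[
\frac1{12}\le\overline{\int_0^{1/2}\lambda1_{\mathcal G}\,ds}\le\big(90N^{-\frac12}\big)^{\frac13}\ \overline{\Big(\int_0^{1/2}\lambda^{3/2}ds\Big)^{2/3}}\,.
\]
This is the claim.\qed

\section{Appendix}\label{App}

We work in the units of \cite{CM}: the strip has height and period $H$, and
\begin{equation}\label{BIH}
\Delta^2w=-\Delta'\theta\quad\mbox{for }0<z<H\,,\qquad w=\partial_zw=0\quad\mbox{for }z\in\{0,H\}\,.
\end{equation}
The argument of \cite{CM} deduces from $|\theta|\le2$ and $\langle\theta\rangle'=0$ a bound on $\int_0^1\langle\theta w\rangle'dz$ that is independent of $H$.

\begin{proposition}\label{pr4}\ \\
For every $N$ there are $H$ and $\theta$, with $|\theta|\le2$ and $\langle\theta\rangle'=0$, such that the solution of (\ref{BIH}) satisfies $\int_0^1\langle\theta w\rangle'dz\gtrsim N^{1/2}$.
\end{proposition}

\begin{proof}
Let $\ell_j=4^j$ and $c_j=\cos(x/\ell_j)$, and let $H$ be a large multiple of $2\pi\ell_N$. Take $\theta=\theta_0+\dots+\theta_N$, where
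\[
\theta_0=1_{\{z<1\}}\,{\rm Im}\prod_{j=1}^N\big(1+iN^{-\frac12}c_j\big)\,,\qquad\theta_j=1_{\{\ell_j<z<2\ell_j\}}\,c_j\quad(j\ge1)\,.
\]
The supports are disjoint, and $|\theta_0|\le(1+1/N)^{N/2}<2$. The frequencies in (\ref{EXP}) are distinct, so $\langle\theta_0\rangle'=0$ and $\langle\theta_0c_j\rangle'=\frac12N^{-1/2}$ for $z<1$. Let $w_j$ solve (\ref{BIH}) with data $\theta_j$. Then
\[
\int_0^1\langle\theta w\rangle'dz=\sum_{j=0}^N\int_0^1\langle\theta_0w_j\rangle'dz\,.
\]
The term $j=0$ is the dissipation of the Stokes flow driven by $\theta_0e_z$, so it is nonnegative. For $j\ge1$ only the wave number $k=1/\ell_j$ occurs. As $H\to\infty$, the Green function of $(k^2-\partial_z^2)^2$ on $(0,H)$ converges locally uniformly to (\ref{GREEN}) with $E(r)=re^{-kr}$. For $z_0<1$ and $\ell_j<z<2\ell_j$ this limit is $\gtrsim z_0^2\ell_j$. So for large $H$ the $j$-th term is $\gtrsim N^{-1/2}k^2\ell_j^2=N^{-1/2}$. We sum over $j$.
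\end{proof}

The step of \cite{CM} that fails for this $\theta$ is the variant of the Coifman-Meyer bilinear estimate in which the second function may depend on the height. The function $\theta$ above is not obtained from a solution of the temperature equation, so the example does not disprove $\Nu\lesssim\Ra^{1/3}$ for convection.

\section{Notations}\label{notations}

\noindent\underline{Components:}
For a vector we write $u=(u',u^z)$ with $u'\in\R^{d-1}$. The operators $\nabla'$ and $\Delta'$ act in $x'$. The coordinate unit vectors are $e_x$ and $e_z$.

\medskip\noindent\underline{Averages:}
\[
\langle g\rangle'=\mbox{the mean of $g$ over a horizontal period},\qquad\langle g\rangle=\limsup_{t_0\to\infty}\frac1{t_0}\int_0^{t_0}\langle g\rangle'dt\,.
\]

\medskip\noindent\underline{Weak solutions:}
The functions $u$ and $T$ belong to $L^2(0,t_0;H^1)$ for every $t_0$ and take their boundary values as traces. The temperature equation and $\nabla\cdot u=0$ hold in the sense of distributions. The momentum equation, with an initial velocity $u_0\in L^2$ if the time derivative is present, is tested with divergence-free Lipschitz fields that vanish at $z\in\{0,1\}$ and for large $t$.

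\medskip\noindent\underline{Constants:}
$A\lesssim B$ means $A\le CB$, and $A=O(B)$ means $|A|\le CB$, with $C$ depending only on $d$. We write $A\sim B$ if $A\lesssim B\lesssim A$.

\end{document}
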